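\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\re}{\textup{Re}}

\begin{document}

\title[Large values for almost all ellipses]{Large values of both signs in the lattice point problem for almost all ellipses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every ellipse, and for every position of its centre, the error term in the lattice point problem is $\Omega_{\pm}((x\log x)^{1/4})$. This is the maximal order predicted by the random model. We also locate large values of both signs in every sufficiently long interval, and bound their frequency from below in almost the whole conjectural range. The proofs rest on an effective linear independence theorem for the frequencies in the Vorono\"i formula, which is optimal up to the constant in the exponent. We derive it from a projection theorem for arbitrary finite families of holomorphic functions.
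\end{abstract}

\maketitle

\section{Introduction}

Let $P(x)=\#\{u\in\Z^2:|u|^2\le x\}-\pi x$ be the error term in the Gauss circle problem, and write $\log_k$ for the $k$-fold iterated logarithm. Hardy proved in 1916 that $P(x)=\Omega_-((x\log x)^{1/4})$. After refinements by Hafner, Soundararajan \cite{So} and others, Lamzouri \cite{La2} recently obtained
$$P(x)=\Omega_-\left((x\log x)^{1/4}(\log_2x)^{\frac34(2^{1/3}-1)}\right).$$
He had conjectured in \cite{La1} that this is the true size of the maxima of both $P$ and $-P$ on every interval $[X,2X]$. Positive values are much harder to produce, and the best bound recorded in \cite{La2} is the one proved by Corr\'adi and K\'atai \cite{CK} in 1967:
\begin{equation}\label{Eq:CK}
P(x)=\Omega_+\left(x^{1/4}\exp\left(c(\log_2x)^{1/4}(\log_3x)^{-3/4}\right)\right).
\end{equation}

The asymmetry has a Diophantine origin. Negative values come from homogeneous approximation, which works for any set of frequencies. Indeed Nowak \cite{No} extended Hardy's bound to smooth ovals dilated about the origin. To prescribe arbitrary phases in the Vorono\"i formula, one needs an effective form of the linear independence of the frequencies. The classical lower bound for a non-zero sum of $k$ square roots is doubly exponentially small in $k$. This explains the shape of \eqref{Eq:CK}. It also confines the large deviation estimates of \cite{La1} to values of size $(\log_2T)^{1/4+o(1)}$, instead of the expected $(\log T)^{1/4+o(1)}$.

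In this paper we overcome this difficulty for generic ellipses.

\subsection{Omega results of both signs}
For an ellipse $\E$ centred at the origin (together with its interior) and a point $z\in\R^2$ we put
$$P_{\E}(x;z):=\#\big(\Z^2\cap(z+\sqrt x\,\E)\big)-|\E|x,$$
where $|\E|$ is the area. We consider two kinds of one-parameter families.
\begin{itemize}
\item[(R)] $\E_\alpha$ is a fixed ellipse, not a disc, rotated by the angle $\alpha\in\R$.
\item[(D)] $\E_\alpha=\{(y_1,y_2):y_1^2+y_2^2/\alpha\le1\}$, where $\alpha>0$.
\end{itemize}
Throughout, $\E_\alpha$ denotes any one of these families.

\begin{thm}\label{Thm:Omega}
For almost every $\alpha$ and every $z\in\R^2$ we have
$$P_{\E_\alpha}(x;z)=\Omega_{\pm}\left((x\log x)^{1/4}\right).$$
\end{thm}

Thus every shape of ellipse other than the circle is covered, in almost every orientation. For $z=0$ this is a statement about the remainder in Weyl's law on a generic flat torus, or on a generic rectangular one, and the new part is the positive sign. For general $z$ the Vorono\"i coefficients change sign, so that homogeneous approximation is not available for either half.

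The order $(x\log x)^{1/4}$ should be best possible. For a generic ellipse the random model is a sum of independent centred variables of size $O(|v|^{-3/2})$, indexed by primitive vectors $v\in\Z^2$ up to symmetry. By Hoeffding's inequality its tails are $O(\exp(-cV^4))$, and the heuristic of \cite{So,La1} then gives the maximal order $(x\log x)^{1/4}$. The extra power of $\log_2x$ for the circle comes from the multiplicities of its frequencies, which are bounded here.

\subsection{The location and frequency of large values}
We use the radius as variable and set $F(t):=t^{-1/2}P_{\E_\alpha}(t^2;z)$. Theorem \ref{Thm:Omega} follows on taking $T=H$ in the last assertion of the next result.

\begin{thm}\label{Thm:Intervals}
For almost every $\alpha$ there is $c>0$ such that for all large $H$, uniformly for $T\ge1$ and $z\in\R^2$, and for both choices of sign,
$$\sup_{t\in[T,T+H]}\pm F(t)\ge c\left(\frac{\log H}{\log_3H}\right)^{1/4}.$$
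For an unbounded set of $H$, depending only on $\E_\alpha$, the factor $\log_3H$ can be omitted.
\end{thm}

In particular, both lower bounds in the analogue of Lamzouri's conjecture hold on every interval $[X,2X]$ with $X$ large, up to a factor $(\log_3X)^{1/4}$. The same loss appears in the range of our large deviation bound. Let $\pr_T$ be normalized Lebesgue measure on $[T,2T]$.

\begin{thm}\label{Thm:Deviations}
For almost every $\alpha$ and every $z$ there are positive constants $b_1,b_2,b_3$ such that, for large $T$ and $b_1\le V\le b_2(\log T/\log_3T)^{1/4}$,
$$\pr_T(F(t)>V)\ge\exp(-b_3V^4)\quad\text{and}\quad\pr_T(F(t)<-V)\ge\exp(-b_3V^4).$$
\end{thm}

\subsection{Linear relations among the frequencies}
The frequencies of $F$ are the numbers $\lambda_v=\lambda_v(\alpha):=\max_{y\in\E_\alpha}v\cdot y$, with $0\ne v\in\Z^2$. In case (D) we have $\lambda_{(m,n)}=\sqrt{m^2+\alpha n^2}$. We call real numbers $\mu_1,\dots,\mu_\ell$ \emph{$\delta$-dissociated} if $|\sum c_i\mu_i|\ge\delta$ for every non-zero $(c_i)\in\{0,\pm1\}^\ell$. For a large integer $N$ let
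$$\V_N:=\{(m,n)\in\Z^2:\gcd(m,n)=1,\ N<n\le2N,\ n<m\le2n\},$$
so that $N^2\ll|\V_N|\le2N^2$.

\begin{thm}\label{Thm:Dissociated}
Let $I$ be a compact interval of parameters. There are $c,C>0$ such that if $N\ge C$ and $5\le p\le N$, then the following holds for all $\alpha\in I$ outside a set of measure at most $Ce^{-p}$. Every $\mathcal S\subset\V_N$ with $|\mathcal S|\ge|\V_N|/36$ has a subset $\mathcal D$ with $|\mathcal D|\ge cN^2$ for which $(\lambda_v(\alpha))_{v\in\mathcal D}$ is $\exp(-CpN^2)$-dissociated.
\end{thm}

For fixed $p$ we get $k\asymp N^2$ frequencies which are dissociated at precision $e^{-O(k)}$. By the pigeonhole principle this cannot be improved. The main ingredient is the following general statement.

\begin{thm}\label{Thm:Projection}
Let $1\le p\le B$. Let $\G$ be a finite set of functions which are holomorphic and bounded by $1$ in $|s|<4$, and real on the real axis. Suppose that
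$$\max_{|s|\le1}|g(s)-g'(s)|\ge e^{-B}\qquad\text{for all distinct }g,g'\in\G.$$
Then for all $\alpha\in[0,1]$ outside a set of measure at most $e^{-p}$, the set $\{g(\alpha):g\in\G\}$ contains at least $\frac13|\G|^{1-e^{-p}}$ points whose mutual distances are at least $\exp(-CpB^2)$. The constant $C$ is absolute.
\end{thm}

Such a family can have $e^{cB^2}$ elements, so the exponent $B^2$ is optimal. A union bound over pairs gives only $B^3$, because a single difference can have a zero of order $\asymp B$. Theorem \ref{Thm:Projection} may be viewed as a version, in unbounded dimension, of the restricted projection theorem of Gan, Guo and Wang \cite{GGW} for the moment curve. Our proof uses the submodularity of entropy and Hermite interpolation at two points. It slices an anisotropic norm into layers and applies submodularity to each, an idea which appears in fixed dimension in the multislicing estimates of B\'enard, He and Zhang \cite{BHZ}.

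\subsection{Final remarks}
The continuous parameter is essential to our method. We do not improve \eqref{Eq:CK} for the circle itself, nor do we treat any explicitly given ellipse. We also prove nothing towards the conjectured upper bounds.

\section{The projection theorem: Proof of Theorem \ref{Thm:Projection}}

We observe a random element of $\G$ to precision $2^{-y}$ on an interval of length $2^{-\rho}$, and ask how large $y$ must be in order to identify it. At this precision the function is a polynomial of degree $y/\rho$. On the worst intervals $y$ may have to grow like $\rho$. We show that on average it only has to grow like $\sqrt\rho$. When $\rho$ is a large multiple of $pB^2$ the degree has dropped to zero, and we are observing a single value.

All constants in this section are absolute. We may assume that $|\G|\ge2$ and that $B$ is large.

\subsection{Entropy and quadratic forms}
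Let $G$ be uniformly distributed on $\G$. By a \emph{form} we mean a positive semidefinite quadratic form on the real span of $\G$. Write such a form as $Q(f)=|Mf|^2$, with $M$ a linear map to a Euclidean space. Let $Y=MG+Z$, where $Z$ is an independent standard Gaussian vector. We define
$$D(Q):=\mathbf H(G\mid Y),\qquad I(Q'\mid Q):=D(Q)-D(Q+Q'),$$
where $\mathbf H$ is Shannon entropy. The following facts are standard.

\begin{lem}\label{Lem:Entropy}
The number $D(Q)\in[0,\log|\G|]$ depends only on $Q$. Moreover:
\begin{itemize}
\item[1.] $D(Q)$ and $I(Q'\mid Q)$ are non-increasing in $Q$.
\item[2.] $0\le I(Q'\mid Q)\le\frac12\max_{\G}Q'$.
\item[3.] If $Q(g-g')\ge X$ for all distinct $g,g'\in\G$, then $D(Q)\le2|\G|e^{-X/8}$.
\end{itemize}
\end{lem}

\begin{proof}
The conditional law $\pi$ of $G$ given $Y$ is proportional to $\exp(Mg\cdot Y-Q(g)/2)$, so the joint law of $(G,\pi)$ depends only on $Q$. The form $Q+Q'$ corresponds to observing both $Y$ and $Y'=M'G+Z'$, with $Z'$ independent of $(G,Z)$. Hence $I(Q'\mid Q)$ is the conditional mutual information of $G$ and $Y'$ given $Y$. It is non-negative, and equals $\mathbf h(Y'\mid Y)-\mathbf h(Z')$, where $\mathbf h$ is differential entropy. Further conditioning decreases this quantity, and it is at most $\mathbf h(Y')-\mathbf h(Z')\le\frac12\ex\, Q'(G)$. Finally, by Jensen's inequality,
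$$D(Q)\le2\,\ex\log\sum_{g}\sqrt{\frac{\pi(g)}{\pi(G)}}\le2\log\ex\sum_ge^{-Q(g-G)/8}\le2|\G|e^{-X/8}.\qedhere$$
\end{proof}

Put $\eta=4^{-pB}$. For $\alpha\in[0,1]$ let $\tau_j(\alpha)$ be the linear functional $f\mapsto\eta f^{(j)}(\alpha)/j!$. By Cauchy's inequality $|\tau_j(\alpha)|\le\eta$ on $\G$. For an integer $\rho\ge1$ and $y>0$ we set
$$Q^n_{\alpha,\rho}(y):=\sum_{0\le j<n}4^{y-j\rho}\tau_j(\alpha)^2,\qquad Q_{\alpha,\rho}(y):=Q^\infty_{\alpha,\rho}(y).$$
We shall follow the quantity
$$\Phi(\rho):=\int_0^1\int_0^\infty D\big(Q_{\alpha,\rho}(y)\big)\,y^{p-1}\,dy\,d\alpha.$$
The factor $\eta$ only serves to make truncation errors negligible. To measure them let $\ep(y):=2^{-pB}e^{-y/(4pB)}$, and note that
\begin{equation}\label{Eq:Error}
\int_0^\infty\ep(y)y^{p-1}dy\le(4B^32^{-B})^p\le2^{-B/2}.
\end{equation}
We write $Q\preceq_yQ'$ if $Q\le Q'+E$ for a form $E$ with $\max_\G E\ll\ep(y)$. By Lemma \ref{Lem:Entropy} this implies $D(Q')\le D(Q)+O(\ep(y))$.

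\subsection{Passing to a smaller scale}
Let $C_0$ be a large constant, and let $u_0$ be large in terms of $C_0$. In this subsection $\rho$ is an integer such that $u:=\rho/p$ lies in $[u_0,B^3]$, and we write $Q_\alpha$ for $Q_{\alpha,\rho}$. Set
\begin{equation}\label{Eq:Parameters}
L=\lfloor u^{1/9}\rfloor,\qquad\theta=\frac1{pL^2},\qquad\kappa=\frac{C_0}{pL^3},\qquad\ell=\lfloor(L-1)\theta\rho\rfloor.
\end{equation}
Then $1\le\ell\le\rho$, $L\le B$, and $C_0/\min(\rho,pB)\le\kappa\le\theta/2$.

\begin{pro}\label{Pro:Step}
We have
$$\Phi(\rho+\ell)\le\left(1+\frac1{2L}+O\Big(\frac1{L^2}\Big)\right)\Phi(\rho)+O\big(B2^{-B/2}\big).$$
\end{pro}

The point is to have $1/(2L)$ here rather than $1/L$. The saving comes from the next lemma, which lets two neighbouring points share the task of determining a polynomial.

\begin{lem}\label{Lem:Hermite}
Let $\alpha,\alpha'\in[0,1]$ with $|\alpha-\alpha'|=2^{-\rho}$. Let $y>0$, and let $n,n'\ge0$ be integers with $n+n'>y/\rho$. Then
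\begin{align}
Q_\alpha(e^{-\theta}y)+Q_{\alpha'}(e^{-\theta}y)&\preceq_yQ_\alpha(e^{\kappa-\theta}y),\label{Eq:Shift}\\
Q_\alpha(e^{-\kappa}y)&\preceq_yQ^n_\alpha(y)+Q^{n'}_{\alpha'}(y).\label{Eq:Hermite}
\end{align}
\end{lem}

\begin{proof}
If $y\le pB$ then both left hand sides are $\ll4^y\eta^2\ll\ep(y)$ on $\G$. So let $y>pB$ and $d=\lfloor y/\rho\rfloor$. Then $d+1\le2\kappa y/C_0$. Decreasing $n$ and $n'$ if necessary, we assume that $n+n'=d+1$.

Put $a_j=2^{-j\rho}\tau_j(\alpha)$ and $a_j'=2^{-j\rho}\tau_j(\alpha')$. Applied to $f$, these are the Taylor coefficients of $\eta f(\alpha+2^{-\rho}s)$ at $0$ and at a point $s_0=\pm1$. Let $\tilde a_j$ be the Taylor coefficients at $s_0$ of the polynomial $A(s)=\sum_{j\le d}a_js^j$. For some constant $C$ we have
$$\sum_{j\le d}\tilde a_j^2\le C^{d+1}\sum_{j\le d}a_j^2,\qquad\sum_{j\le d}a_j^2\le C^{d+1}\Big(\sum_{j<n}a_j^2+\sum_{j<n'}\tilde a_j^2\Big).$$
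The first inequality follows from the binomial theorem. For the second, write $A=A_1+s^nA_2$ with $\deg A_1<n$ and $\deg A_2<n'$. Then $A_2$ is the Taylor polynomial of order $n'-1$ of $s^{-n}(A-A_1)$ at $s_0$, and the $j$-th Taylor coefficient of $s^{-n}$ there has modulus at most $2^{n+j}$.

Now consider the form $R=\sum_{j>d}(a_j^2+a_j'^2)+\sum_{j\le d}(a_j'-\tilde a_j)^2$. On $\G$ we have $|a_j|,|a_j'|\le\eta2^{-j\rho}$, and $|a_j'-\tilde a_j|\le\sum_{i>d}2^i|a_i|$. After enlarging $C$ we therefore have $\max_\G R\le C^{d+1}\eta^24^{-y}$, together with the inequalities of forms
\begin{align*}
\sum_{j\ge0}(a_j^2+a_j'^2)&\le C^{d+1}\Big(\sum_{j\ge0}a_j^2+R\Big),\\
\sum_{j\ge0}a_j^2&\le C^{d+1}\Big(\sum_{j<n}a_j^2+\sum_{j<n'}a_j'^2+R\Big).
\end{align*}
We multiply these by $4^{e^{-\theta}y}$ and $4^{e^{-\kappa}y}$ respectively. If $C_0$ is large then $C^{2(d+1)}\le4^{\kappa y/4}$, whereas $e^{\kappa-\theta}-e^{-\theta}$, $1-e^{-\theta}$ and $1-e^{-\kappa}$ all exceed $\kappa/2$. So the main terms are bounded by the right hand sides of \eqref{Eq:Shift} and \eqref{Eq:Hermite}. The terms involving $R$ are at most $\eta^24^{-\kappa y/4}\le\ep(y)$ on $\G$.
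\end{proof}

\begin{proof}[Proof of Proposition \ref{Pro:Step}]
For $0\le r\le L$ and $y>0$ let $n_r(y)$ be the number of integers $j\ge0$ with $j\ell\le(e^{r\theta}-1)y$. By \eqref{Eq:Parameters},
\begin{equation}\label{Eq:nr}
n_r(y)>\frac{r\theta y}{\ell}\ge\frac r{L-1}\cdot\frac y\rho.
\end{equation}
For $r<L$ we define
\begin{align*}
U_r(\alpha,y)&:=Q_\alpha^{n_r(y)}(y)-Q_\alpha^{n_r(y)}(e^{-\theta}y),\\
f_r(\alpha,y)&:=I\big(U_r(\alpha,y)\mid Q_\alpha(e^{-\theta}y)\big),
\end{align*}
and $\Psi_r:=\int_0^1\int_0^\infty f_r(\alpha,y)y^{p-1}\,dy\,d\alpha\ge0$.

We first slice the observation at scale $\rho+\ell$ into layers. Fix $\alpha$ and $y$, and put $y_r=e^{-r\theta}y$ and $n_r=n_r(y_r)$. Then $j<n_r$ if and only if $y-j\ell\ge y_r$, so $n_0\le\dots\le n_L$. Let
$$S_r:=Q_\alpha(y_L)+\sum_{r\le i<L}U_i(\alpha,y_i).$$
By telescoping, the coefficient of $4^{-j\rho}\tau_j(\alpha)^2$ in $S_r$ is $4^{y_i}$, where $i$ is the least index in $[r,L)$ with $j<n_i$, and $i=L$ if there is none. Hence $S_r\le Q_\alpha(y_r)$, and for $j<n_L$ the coefficient in $S_0$ is at most $4^{y-j\ell}$. By \eqref{Eq:nr}, the terms of $S_0$ with $j\ge n_L$ contribute $\ll\eta^24^{-y_L/L}\ll\ep(y)$ on $\G$. Thus $S_0\preceq_yQ_{\alpha,\rho+\ell}(y)$. Part 1 of Lemma \ref{Lem:Entropy} gives
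$$D(S_{r+1})-D(S_r)=I\big(U_r(\alpha,y_r)\mid S_{r+1}\big)\ge f_r(\alpha,y_r),$$
and therefore
$$D\big(Q_{\alpha,\rho+\ell}(y)\big)\le D\big(Q_\alpha(y_L)\big)-\sum_{r<L}f_r(\alpha,y_r)+O(\ep(y)).$$
We integrate against $y^{p-1}dy\,d\alpha$. Using \eqref{Eq:Error}, $pL\theta=1/L$ and $e^{pr\theta}\ge1$, we obtain
\begin{equation}\label{Eq:Layers}
\Phi(\rho+\ell)\le e^{1/L}\Phi(\rho)-\sum_{r<L}\Psi_r+O(2^{-B/2}).
\end{equation}

Next we pair the layers. Let $r+r'=L-1$, and let $\alpha'$ be obtained by changing the $\rho$-th binary digit of $\alpha$. The map $\alpha\mapsto\alpha'$ preserves Lebesgue measure on $[0,1]$. Put $U=U_r(\alpha,y)$, $U'=U_{r'}(\alpha',y)$ and $S=Q_\alpha(e^{-\theta}y)+Q_{\alpha'}(e^{-\theta}y)$. We have $S+U+U'\ge Q_\alpha^{n_r(y)}(y)+Q_{\alpha'}^{n_{r'}(y)}(y)$, and $n_r(y)+n_{r'}(y)>y/\rho$ by \eqref{Eq:nr}. So Lemmas \ref{Lem:Entropy} and \ref{Lem:Hermite} give
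\begin{align*}
f_r(\alpha,y)+f_{r'}(\alpha',y)&\ge I(U\mid S)+I(U'\mid S+U)\\
&=D(S)-D(S+U+U')\\
&\ge D\big(Q_\alpha(e^{\kappa-\theta}y)\big)-D\big(Q_\alpha(e^{-\kappa}y)\big)-O(\ep(y)).
\end{align*}
Integrating, and using $e^{p(\theta-\kappa)}-e^{p\kappa}\ge p(\theta-2\kappa)$, we find that
$$\Psi_r+\Psi_{L-1-r}\ge\Big(\frac1{L^2}-\frac{2C_0}{L^3}\Big)\Phi(\rho)-O(2^{-B/2}).$$
It remains to sum over $r$ and insert the result in \eqref{Eq:Layers}.
\end{proof}

\subsection{Completion of the proof}
Let $f$ be the difference of two distinct elements of $\G$, and let $\alpha\in[0,1]$. Then $e^{-B}\le\sum_j2^j|f^{(j)}(\alpha)|/j!$, and the $j$-th term is at most $2(2/3)^j$. Hence $|f^{(j)}(\alpha)|/j!\ge e^{-O(B)}$ for some $j\ll B$. Counting vectors of Taylor coefficients, we deduce that $\log|\G|\ll B^2$. For $\rho_0=\lceil u_0p\rceil$ we also deduce that $Q_{\alpha,\rho_0}(y)(f)\ge4^{y-C_1pB}$, with a constant $C_1\ge1$. Part 3 of Lemma \ref{Lem:Entropy} now gives $D(Q_{\alpha,\rho_0}(y))\le e^{-y}$ for $y\ge2C_1pB$, so that
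$$\Phi(\rho_0)+1\le(C_2pB)^p\log|\G|.$$

Let $A$ be a large constant, and assume $B\ge A$. Define $\rho_{i+1}=\rho_i+\ell_i$, where $\ell_i$ and $L_i$ are given by \eqref{Eq:Parameters} with $\rho=\rho_i$. We stop at the first term $\rho\ge ApB^2$. Then $\rho\le2ApB^2$, and there are at most $B^4$ steps. We have
$$p\log\frac{\rho_{i+1}}{\rho_i}=\frac1{L_i}+O\Big(\frac1{L_i^2}\Big),\qquad\sum_i\frac1{L_i}\log\frac{\rho_{i+1}}{\rho_i}\ll\int_{1}^\infty\frac{du}{u^{10/9}}\ll1,$$
and in particular $\sum_iL_i^{-2}\ll p$. Iterating Proposition \ref{Pro:Step} we obtain
$$\Phi(\rho)\le C_3^p\Big(\frac\rho{\rho_0}\Big)^{p/2}\big(\Phi(\rho_0)+1\big)\le\Big(\frac{C_4\rho}{\sqrt A}\Big)^p\log|\G|,$$
where $C_3,C_4$ do not depend on $A$. Since $D(Q_{\alpha,\rho}(y))$ is non-increasing in $y$, it follows that for $A$ large enough
$$\int_0^1D\big(Q_{\alpha,\rho}(\rho)\big)\,d\alpha\le p\rho^{-p}\Phi(\rho)\le e^{-2p}\log|\G|.$$
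Hence $D(Q_{\alpha,\rho}(\rho))\le e^{-p}\log|\G|$ outside a set of measure at most $e^{-p}$.

Fix such an $\alpha$. The terms $j\ge1$ of $Q_{\alpha,\rho}(\rho)$ contribute at most $2\eta^2\le1$ on $\G$. By Lemma \ref{Lem:Entropy}, the mutual information of $G$ and $Y=2^\rho\eta G(\alpha)+Z$ is therefore at least $(1-e^{-p})\log|\G|-\frac12$. Let $\mathcal N$ be a maximal $2^{-\rho}$-separated subset of $\{g(\alpha):g\in\G\}$, and let $W\in\mathcal N$ be a point nearest to $G(\alpha)$, chosen as a function of $G$. Given $W$, the variable $2^\rho\eta G(\alpha)$ is within $1$ of a constant. So the same mutual information is at most $\mathbf H(W)+\frac12\le\log|\mathcal N|+\frac12$. We conclude that $|\mathcal N|\ge e^{-1}|\G|^{1-e^{-p}}$, which proves Theorem \ref{Thm:Projection}. \qed

\section{Linear relations: Proof of Theorem \ref{Thm:Dissociated}}

From now on constants may depend on the family and on $I$. We shall apply Theorem \ref{Thm:Projection} with $B\asymp N$ to the subset sums of the functions $\lambda_v$, $v\in\V_N$. Their separation comes from a Chebyshev polynomial construction, of the kind used by Borwein, Erd\'elyi and K\'os \cite{BEK} for polynomials with bounded coefficients.

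\begin{lem}\label{Lem:Chebyshev}
Let $0<\gamma\le1$ and $k\ge1$. Let $u_1<\dots<u_k$ be points of $[0,1]$ with gaps at least $\gamma$, and let $w_i$ be real numbers with $1\le|w_i|\le4$. Then $|\sum_iw_iu_i^j|\ge\exp(-O(\gamma^{-1/2}))$ for some integer $0\le j\ll\gamma^{-1/2}$.
\end{lem}

\begin{proof}
Let $T_m$ be the Chebyshev polynomial of degree $m=\lceil2\gamma^{-1/2}\rceil$. The polynomial
$$A(x)=\left(\frac{1-T_m(1-2x)}{2m^2x}\right)^2$$
satisfies $A(0)=1$ and $0\le A(x)\le(m^2x)^{-2}$ on $(0,1]$. Hence
$$\Big|\sum_iw_iA(u_i-u_1)\Big|\ge1-4\sum_{i\ge1}\frac1{(4i)^2}\ge\frac12.$$
The lemma follows, since $A(x-u_1)$ has degree less than $2m$ and coefficients of modulus at most $e^{O(m)}$.
\end{proof}

The next lemma is an approximate form of a standard argument with monomial orders.

\begin{lem}\label{Lem:Extract}
Suppose that the subset sums of $\mu_1,\dots,\mu_\ell$ include at least $2^{\ell/2}$ numbers with mutual distances at least $2\cdot4^\ell\delta$. Then there is a $\delta$-dissociated subfamily of size $\gg\ell$.
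\end{lem}

\begin{proof}
Order $\Z_{\ge0}^\ell$ by the sum of the coordinates, breaking ties lexicographically. This order is compatible with addition. Let $\mathcal M$ be the set of vectors with sum at most $\ell$, so that $|\mathcal M|\le4^\ell$. Call $a\in\mathcal M$ reduced if the $\mu_i$ with $a_i>0$ are $\delta$-dissociated.

If $a$ is not reduced, there is a non-zero $c\in\{0,\pm1\}^\ell$, supported in the support of $a$, with $|c\cdot\mu|<\delta$. One of $a\pm c$ precedes $a$, and so lies in $\mathcal M$. Repeating this, we see that every subset sum is at distance less than $4^\ell\delta$ from $a\cdot\mu$ for some reduced $a$. Thus there are at least $2^{\ell/2}$ reduced vectors. If the largest $\delta$-dissociated subfamily has size $r$, their number is at most $\sum_{i\le r}\binom\ell i^2\le(e\ell/r)^{2r}$. Hence $r\gg\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Dissociated}]
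In case (R), after translating $\alpha$, we have
$$\lambda_v(\alpha)=|v|\,h(\theta_v-\alpha),\qquad h(\theta)=a\sqrt{1-b\cos2\theta},$$
where $\theta_v$ is the argument of $v$, $a>0$ and $0<b<1$. We choose $r_0>0$ so that $h$ is holomorphic and bounded in the strip $|\textup{Im}\,\theta|<4r_0$. In case (D) we take $r_0=1/4$. In both cases, for $\alpha_0\in I$ and $v\in\V_N$, the function $\lambda_v(\alpha_0+r_0s)$ is holomorphic and $O(N)$ in $|s|<4$. We claim that for every non-zero $(c_v)\in\{0,\pm1\}^{\V_N}$, the function $g=\sum_vc_v\lambda_v$ satisfies
\begin{equation}\label{Eq:Separation}
\max_{|s|\le1}|g(\alpha_0+r_0s)|\ge e^{-O(N)}.
\end{equation}
Note that the ratios $m/n$ with $v=(m,n)\in\V_N$ lie in $(1,2]$ and differ by at least $1/(4N^2)$.

In case (D), the $j$-th Taylor coefficient of $g(\alpha_0+s/4)$ at $0$ is
$$\binom{1/2}j4^{-j}\sum_vc_v\lambda_v(\alpha_0)u_v^j,\qquad u_v=\frac1{\alpha_0+(m/n)^2}.$$
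The $u_v\in[0,1]$ have gaps $\gg N^{-2}$, and the $\lambda_v(\alpha_0)\ge1$ are within a factor $4$ of each other. As $|\binom{1/2}j|\ge4^{-j}$, the claim follows from Cauchy's inequality and Lemma \ref{Lem:Chebyshev}, applied to the $v$ with $c_v\ne0$.

In case (R) we apply the lemma in the same way to the weights $c_v|v|$ and the points $u_v=\cos2\theta_v=(m^2-n^2)/(m^2+n^2)$. Each power $\cos^k2\theta$ is a convex combination of the $\cos2j\theta$ with $j\le k$. Hence $|\sum_vc_v|v|e^{-2ij\theta_v}|\ge e^{-O(N)}$ for some $0\le j\ll N$. The Fourier coefficient $\widehat g(2j)$ is this sum multiplied by $\widehat h(2j)$. All non-constant terms in the binomial expansion of $h$ have negative coefficients, and the powers of $\cos2\theta$ have non-negative Fourier coefficients. Thus $|\widehat h(2j)|\gg(b/8)^j$, and so $\max_\R|g|\ge e^{-O(N)}$. Since $g$ is periodic and $O(N^3)$ in the strip, a bounded number of applications of the three circles theorem gives \eqref{Eq:Separation}.

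Let $k=|\V_N|$, and let $\G$ consist of the $2^k$ subset sums of the functions $\lambda_v(\alpha_0+r_0s)$, divided by a suitable constant multiple of $N^3$. By \eqref{Eq:Separation}, Theorem \ref{Thm:Projection} applies with $N\le B\ll N$. For all $\alpha\in[\alpha_0,\alpha_0+r_0]$ outside a set of measure at most $r_0e^{-p}$, it provides at least $2^{0.99k}/3$ subsets of $\V_N$ whose sums are $\exp(-O(pN^2))$-separated.

Now let $\mathcal S\subset\V_N$ have size $\ell\ge k/36$. At least $2^{\ell-k/100}/3\ge2^{\ell/2}$ of these subsets agree outside $\mathcal S$. So Lemma \ref{Lem:Extract} applies to $(\lambda_v(\alpha))_{v\in\mathcal S}$ with $\delta=\exp(-O(pN^2))$. Covering $I$ by finitely many intervals $[\alpha_0,\alpha_0+r_0]$ finishes the proof.
\end{proof}

We also need to know that distinct frequencies are not too close. Write $w\sim v$ if $w=\pm v$ in case (R), and if $w$ and $v$ agree up to the signs of their coordinates in case (D). Clearly $w\sim v$ implies $\lambda_w=\lambda_v$.

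\begin{lem}\label{Lem:Spacing}
For almost every $\alpha$ we have $|\lambda_v-\lambda_w|\gg_\alpha(|v|+|w|)^{-11}$ whenever $v\not\sim w$.
\end{lem}

\begin{proof}
In case (D), $\lambda_v^2-\lambda_w^2$ is a non-zero integer polynomial in $\alpha$ of degree at most one. In case (R), viewing $v,w$ as Gaussian integers, it equals
$$a^2\left(|v|^2-|w|^2-b\,\re\big((v^2-w^2)e^{-2i\alpha}\big)\right),$$
with $|v^2-w^2|\ge1$. In both cases, for $0<\xi<1$, it has modulus less than $\xi$ on a subset of $I$ of measure $O(\sqrt\xi)$. We take $\xi=(|v|+|w|)^{-10}$, apply the Borel--Cantelli lemma, and discard the countably many $\alpha$ at which one of these functions vanishes.
\end{proof}

\section{Large values: Proofs of Theorems \ref{Thm:Intervals} and \ref{Thm:Deviations}}

Fix $\alpha\in I$ satisfying Lemma \ref{Lem:Spacing}. Constants may now also depend on $\alpha$. We call $(N,p)$ \emph{admissible} if $p\ge5$ and the conclusion of Theorem \ref{Thm:Dissociated} holds for $\alpha$, $N$ and $p$. Both theorems will follow from the next proposition, which we prove with a classical Riesz product.

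\begin{pro}\label{Pro:Riesz}
There are $c_1,C_5>0$ with the following property. Let $N$ be large, let $(N,p)$ be admissible, and let $H\ge\exp(C_5pN^2)$. For any $T\ge1$, $z\in\R^2$ and $\sigma=\pm1$ there is a continuous function $\ph$, supported in $[T,T+H]$, such that
$$0\le\ph\le\frac{4^{N^2+1}}H,\qquad\int\ph(t)\,dt\le2,\qquad\sigma\int F(t)\ph(t)\,dt\ge c_1\sqrt N.$$
\end{pro}

We use the Vorono\"i formula in the following weak form. Put
$$\beta_w:=\pi^{-2}|\E_\alpha|\,\lambda_w^{-3/2}\cos(2\pi w\cdot z).$$

\begin{lem}\label{Lem:Voronoi}
Let $\ph$ be continuous and compactly supported in $[1,\infty)$, with $\widehat\ph(\xi)\ll_\ph\xi^{-2}$. Then, uniformly in $z$ and $\ph$,
$$\int F(t)\ph(t)\,dt=\sum_{w\ne0}\beta_w\int\cos\Big(2\pi\lambda_wt-\frac{3\pi}4\Big)\ph(t)\,dt+O\big(\|\ph\|_1\big).$$
\end{lem}

\begin{proof}
For $t\ge1$, the Fourier transform of the indicator function of $t\E_\alpha$ at a lattice point $w\ne0$ is
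$$\frac{|\E_\alpha|t}{\pi\lambda_w}J_1(2\pi\lambda_wt)=\frac{|\E_\alpha|\sqrt t}{\pi^2\lambda_w^{3/2}}\cos\Big(2\pi\lambda_wt-\frac{3\pi}4\Big)+O\big(t^{-1/2}|w|^{-5/2}\big).$$
Convolve the indicator function with a smooth, even, compactly supported approximate identity, apply Poisson summation, and integrate against $t^{-1/2}\ph(t)$. The error terms are summable over $w$. The smoothed counting function converges to the sharp one boundedly and almost everywhere on the support of $\ph$. Hence dominated convergence on both sides gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pro:Riesz}]
By Dirichlet's theorem, for each $v=(m,n)\in\V_N$ there is an integer $1\le q\le36$ such that both numbers $q(mz_1\pm nz_2)$ are within $1/6$ of an integer. Then $\beta_w\gg N^{-3/2}$ for all $w\sim qv$. One value of $q$ serves for a set $\mathcal S$ of at least $|\V_N|/36$ vectors. Take the corresponding set $\mathcal D$, and let $\Lambda=\{q\lambda_v:v\in\mathcal D\}$. This set is $\delta$-dissociated with $\delta=\exp(-CpN^2)$, and its size $\ell$ satisfies $N^2\ll\ell\le2N^2$. By Lemma \ref{Lem:Spacing},
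\begin{equation}\label{Eq:Gain}
\sum_{w:\,\lambda_w\in\Lambda}\beta_w\gg\sqrt N,
\end{equation}
and $|\lambda_w-\mu|\ge\delta$ whenever $\mu\in\Lambda$ and $\lambda_w\ne\mu$.

Let $K(t)=\max(0,1-|t|)$, so that $\widehat K(\xi)=(\sin\pi\xi/\pi\xi)^2$. Put $W=H/4$, $t_0=T+H/2$ and $M=2\max\Lambda\asymp N$. If $C_5$ is large then
\begin{equation}\label{Eq:Decay}
\widehat K(W\xi)\le9^{-\ell}\qquad\text{for }|\xi|\ge\delta.
\end{equation}
For a small constant $\ep\in(0,1)$ we define
$$R(s)=\frac1WK\Big(\frac{s-t_0}W\Big)\prod_{\mu\in\Lambda}\left(1+\sigma\ep\cos\Big(2\pi\mu s-\frac{3\pi}4\Big)\right),$$
and $\ph(t)=\int MK(M(t-s))R(s)\,ds$. Then $\ph$ is supported in $[T,T+H]$ and $0\le\ph\le2^\ell/W$. For $c\in\{0,\pm1\}^\Lambda$ write $|c|=\sum_\mu|c_\mu|$ and $\langle c\rangle=\sum_\mu c_\mu\mu$. Expanding the product and using \eqref{Eq:Decay}, we get $\int\ph=\int R\le1+3^\ell9^{-\ell}\le2$. The same expansion gives
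$$\int\cos\Big(2\pi\lambda t-\frac{3\pi}4\Big)\ph(t)\,dt=\widehat K(\lambda/M)\,m(\lambda),$$
where
$$m(\lambda)=\re\sum_c\Big(\frac{\sigma\ep}2\Big)^{|c|}e^{-\frac{3\pi i}4(1+\sum_\mu c_\mu)}e^{2\pi i(\lambda+\langle c\rangle)t_0}\widehat K\big(W(\lambda+\langle c\rangle)\big).$$

Let $\lambda=\lambda_w$. By \eqref{Eq:Decay}, the terms with $|c|\le1$ contribute $\frac{\sigma\ep}2\mathbf 1_{\lambda\in\Lambda}+O(\ell9^{-\ell})$. Since $\widehat K\ge0$, the sum of the moduli of the other terms is at most
$$\ep^2\sum_c2^{-|c|}\widehat K\big(W(\lambda+\langle c\rangle)\big)=\ep^2\int e^{2\pi i\lambda s}\prod_{\mu\in\Lambda}(1+\cos2\pi\mu s)\,K\Big(\frac sW\Big)\frac{ds}W.$$
The last integral is at most its value at $\lambda=0$, which is at most $2$ as before. Finally $\sum_w|\beta_w|\widehat K(\lambda_w/M)\ll\sqrt N$, and $\widehat K(\lambda/M)\gg1$ for $\lambda\in\Lambda$. Lemma \ref{Lem:Voronoi} and \eqref{Eq:Gain} now yield, for some $c_2>0$,
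$$\sigma\int F(t)\ph(t)\,dt\ge\big(c_2\ep-O(\ep^2+\ell9^{-\ell})\big)\sqrt N-O(1).$$
We conclude by taking $\ep$ small enough and then $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Intervals}]
Under the hypotheses of Proposition \ref{Pro:Riesz}, the supremum of $\sigma F$ on $[T,T+H]$ is at least $c_1\sqrt N/2$.

Take $p=2\log\log N$ in Theorem \ref{Thm:Dissociated}. The exceptional measure is $O((\log N)^{-2})$, which is summable over powers of two. So for almost every $\alpha\in I$, the pair $(N,2\log\log N)$ is admissible whenever $N$ is a large power of two. Given a large $H$, we choose the largest such $N$ with $2C_5N^2\log\log N\le\log H$. Then $N^2\asymp\log H/\log_3H$, and the first assertion follows.

For a fixed integer $p\ge5$, Fatou's lemma shows that the set of $\alpha\in I$ for which $(N,p)$ is admissible for only finitely many $N$ has measure at most $Ce^{-p}$. Hence for almost every $\alpha\in I$ there is a $p$ such that $(N,p)$ is admissible infinitely often. The values $H=\exp(C_5pN^2)$ then give the second assertion. Since $I$ was arbitrary, the theorem is proved.
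\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Deviations}]
Let $N$ be the least power of two with $c_1\sqrt N\ge4V$, so that $N^2\asymp V^4$. If $b_1$ is large and $b_2$ is small, then $(N,2\log\log N)$ is admissible and Proposition \ref{Pro:Riesz} applies with $H=T$. The set where $\sigma F\le V$ contributes at most $2V$ to $\sigma\int F\ph$. By the Cauchy--Schwarz inequality,
$$2V\le\int_{\sigma F>V}\sigma F\ph\le4^{N^2+1}\,\pr_T(\sigma F(t)>V)^{1/2}\left(\frac1T\int_T^{2T}F(t)^2dt\right)^{1/2}.$$
Bleher \cite{Bl} proved that for every smooth oval of positive curvature and every centre, $F$ is almost periodic in the Besicovitch $B^2$ sense. In particular the last factor is bounded. Therefore $\pr_T(\sigma F(t)>V)\gg16^{-N^2}$, as required.
\end{proof}

\end{document}
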